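\documentclass[12pt]{amsart}

\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\const}{\operatorname{const}}

\begin{document}

\begin{abstract}
We prove that every metric space of Assouad dimension less than $2$
bilipschitz embeds in $L_1$, and that so does every metric space which has a
Lipschitz light map to such a space. Cheeger and Kleiner proved the second
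statement when the target of the map is the real line. Our class of spaces is
strictly larger than theirs: it contains a compact space with no Lipschitz
light map to any $\R^n$. The bound on the dimension is optimal, since there is
a compact space of Assouad dimension $2$ which does not bilipschitz embed
in $L_1$.

The embedding is given by a random function, whose level sets are tilted at
every scale. We show that a bounded number of tilts suffices at any one
location and scale, and that the earlier ones can be absorbed in a monotone
reparametrization which preserves $L_1$ distances.
\end{abstract}

\title[Dimension below two and embedding in $L_1$]{Metric spaces over a base
of dimension less than two, and bilipschitz embedding in $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\tableofcontents}

\section{Introduction}

\subsection*{Overview}
Cheeger and Kleiner \cite{CK13} showed that a metric space bilipschitz embeds
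in $L_1$ if it carries a Lipschitz function whose level sets are totally
disconnected in a quantitative sense. In this paper we replace the real line,
as the target of that function, by an arbitrary metric space of Assouad
dimension less than $2$. We also show by examples that this enlarges the class
of spaces covered, and that dimension $2$ cannot be allowed.

\subsection*{Spaces of dimension less than two}
A metric space is {\bf $(C_0,q)$-homogeneous} if, whenever $0<r\le R$, each
subset of diameter $\le R$ can be covered by at most $C_0(R/r)^q$ sets of
diameter $\le r$. Its {\bf Assouad dimension} is the infimum of the exponents
$q$ for which this holds with some $C_0$. The simplest form of our result is:

\begin{theorem}
\label{thm-special}
Every metric space of Assouad dimension less than $2$ has a bilipschitz
embedding in $L_1(Z,\mu)$, for some measure space $(Z,\mu)$.
\end{theorem}

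For instance, the theorem applies to every Ahlfors $Q$-regular space with
$Q<2$. It also applies to every subset of Assouad dimension less than $2$ of
the Heisenberg group, although the group itself does not embed \cite{CK10a}.
The inequality in the hypothesis has to be strict:

\begin{theorem}
\label{thm-sharp}
There is a compact metric space of Assouad dimension $2$ which has no
bilipschitz embedding in $L_1$.
\end{theorem}

\subsection*{Lipschitz light maps}
In the general statement only a base space is required to have small
dimension. The space to be embedded need not be doubling.

\begin{definition}[\cite{CK13,Dav21}]
An {\bf $r$-path} is a finite sequence of points in which consecutive terms
are at distance $\le r$. The {\bf $r$-components} of a metric space are the
classes of points which can be joined by $r$-paths. For $C\ge1$, a
$1$-Lipschitz map $u:X\to Y$ is {\bf $C$-light} if for all $r>0$ and all
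$W\subset Y$ with $\diam W\le r$, the $r$-components of $u^{-1}(W)$ have
diameter $\le Cr$. A map is {\bf Lipschitz light} if it is $C$-light for some
$C$ after the metric on $Y$ is rescaled. The {\bf Lipschitz dimension} of $X$
is the least $n$ for which there is a Lipschitz light map $X\to\R^n$, and is
infinite if there is no such $n$.
\end{definition}

We can now state the main theorem.

\begin{theorem}
\label{thm-main}
For every $q<2$ and $C_0\ge1$ there is a constant $D=D(C_0,q)$ with the
following property. If a metric space $X$ has a $C$-light map to a
$(C_0,q)$-homogeneous metric space $Y$, then $X$ embeds in $L_1$ with
distortion at most $DC$.
\end{theorem}

The case $Y=\R$ is the main embedding theorem of \cite{CK13}, and the case of
the identity map is Theorem \ref{thm-special}. The linear dependence on $C$
cannot be improved: the constant map on a bounded degree expander with $n$
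vertices is $O(\log n)$-light, and every embedding of the expander in $L_1$
has distortion $\ge\const\cdot\log n$ \cite{LLR95}.

One cannot deduce Theorem \ref{thm-main} from \cite{CK13} by composing with a
Lipschitz light map $Y\to\R$, since there may be none:

\begin{theorem}
\label{thm-infinite}
There is a compact metric space of Assouad dimension $1$ and infinite
Lipschitz dimension.
\end{theorem}

\subsection*{Relation to earlier work}
Since \cite{CK13}, a number of spaces have been shown to have Lipschitz
dimension $1$, and hence to embed in $L_1$. They include Sierpi\'nski carpets
\cite{Dav21}, quasiconformal trees \cite{FG22}, shortcut Laakso spaces
\cite{BW25}, and the standard slit carpet \cite{EJ26}. In the other direction,
Lee and Sidiropoulos \cite{LS11} constructed a doubling space which does not
embed in $L_1$ and which, as noted in \cite{Dav21}, has Lipschitz dimension
$2$. So the line was known to be an admissible base, and the plane was known
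not to be. Theorem \ref{thm-main} treats all bases of lower dimension than the
plane. The space in Theorem \ref{thm-sharp} is a sparse variant of the one in
\cite{LS11}.

Recent preprints of OpenAI \cite{OAI26a,OAI26b} prove uniform bounds on the
$L_1$ distortion of planar graphs and of graphs of bounded treewidth. Those
results restrict the minors of a graph and allow any dimension, while ours
makes no assumption on minors. We neither use nor recover them.

\subsection*{Discussion of the proof of Theorem \ref{thm-main}}
We think of a map to $L_1$ as a random function $F:X\to\R$, the distance
between the images of $x$ and $y$ being $\E|F(x)-F(y)|$. If $\phi:\R\to\R$ is
a random increasing function with $\E\phi(t)=t$ for all $t$, then
$\E|\phi(t)-\phi(t')|=|t-t'|$. Thus a function $f$ can be composed with any
number of independent maps of this kind at no cost. When the level sets of $f$
fall into small pieces, one can use independent maps on different pieces, and
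so separate points on the same level. This is, in different language, the
diffusion of \cite{CK13}; compare also the treatment of series-parallel graphs
in \cite{CJLV08}.

By Theorem \ref{thm-infinite}, it may happen that every Lipschitz function $f$
on $Y$ is almost constant along some relatively long paths. To separate the
points of such a path we pass to $f+sg$, where $s$ is a small symmetric random
number and $g$ is a function which we call a {\bf tilt}. This does have a
cost, so we cannot let tilts accumulate over all scales. We construct $g$ so
that at each smaller scale and location one of two things happens. Either $g$
is a function of $f$ there, in which case $f+sg=\phi\circ f$ and the tilt can
be discarded; or $g$ varies by a definite amount on the long paths in a thin
slab $\{|f-t|\le\tau\}$. The construction uses the fact that in dimension less
than $2$, most slabs have only small components.

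The tilts which have not been discarded form a stack. A second use of the
dimension bound shows that for most $s$, the function $g$ is almost constant
on the long paths in a still thinner slab of $f+sg$. Hence each tilt in the
stack removes a ball of definite size from the region occupied by long paths.
Since $Y$ is doubling, this can happen only a bounded number of times. We may
therefore limit the height of the stack once and for all, and still have room
for a new tilt with probability at least $\frac12$. A bounded list of active
perturbations also appears in \cite{OAI26b}, where the bound comes from the
size of the bags in a tree decomposition.

\subsection*{Organization of the paper}
Section \ref{sec-prelim} records two consequences of the dimension bound and
fixes the constants. Tilts are constructed in Section \ref{sec-tilts}, and
stacks in Section \ref{sec-stacks}. Theorem \ref{thm-main} is proved in
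Section \ref{sec-proof}. Section \ref{sec-examples}, which is independent of
the others, contains the proofs of Theorems \ref{thm-sharp} and
\ref{thm-infinite}.

\section{Notation and preliminaries}
\label{sec-prelim}

Through Section \ref{sec-proof}, we let $u:X\to Y$ be a $C$-light map to a
$(C_0,q)$-homogeneous space. Increasing $q$ if necessary, we take $1\le q<2$.
Balls $B(c,r)$ are closed. Note that homogeneity, with the same constants, is
inherited by subsets and is unaffected by rescaling.

\begin{assumption}
\label{ass-finite}
Until Section \ref{subsec-general}, the spaces $X$ and $Y$ are finite.
\end{assumption}

\subsection{Slabs of Lipschitz functions}
In this subsection $A$ is a $(C_0,q)$-homogeneous space of diameter $\le12$,
and $c\in A$ is a basepoint. Put $C_1=8\cdot12^qC_0$.

\begin{lemma}
\label{lem-count}
Let $f:A\to\R$ be $1$-Lipschitz, $0<\ell\le1$ and $\lambda>0$. There are at
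most $C_1\ell^{1-q}/\lambda$ values $t\in\ell\Z$ for which the slab
$\{|f-t|\le\ell\}$ has an $\ell$-component of diameter $>\lambda$.
\end{lemma}

\begin{proof}
Cover $A$ by at most $C_0(12/\ell)^q$ sets of diameter $\le\ell$. Each of them
meets at most four slabs. An $\ell$-component which meets $p$ of these sets
has diameter $\le2p\ell$, so each slab being counted meets more than
$\lambda/(2\ell)$ of them.
\end{proof}

For $f:A\to\R$ and $\tau>0$, let $Z_\tau(f)$ be the union of those
$\tau$-components of $\{|f-f(c)|\le\tau\}$ which have diameter $>1$. If
$f(c)=\tilde f(c)$, then
\begin{equation}
\label{eqn-monotone}
\sup|f-\tilde f|\le\tau-\tilde\tau
\quad\Longrightarrow\quad
Z_{\tilde\tau}(\tilde f)\subset Z_\tau(f)\,.
\end{equation}

\begin{lemma}
\label{lem-pencil}
Given $L\ge1$ and $\delta,\eta\in(0,1)$, there are a number
$\tau\in(0,\delta]$ and a finite set $S=-S\subset[-\delta,\delta]$ with a
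nonzero element, depending only on $L,\delta,\eta,C_0,q$, such that the
following holds. If $f:A\to\R$ is $1$-Lipschitz and $g:A\to\R$ is
$L$-Lipschitz, then
$$
|g-g(c)|<\tfrac14\quad\text{on}\quad Z_\tau(f+sg)
$$
for all but a fraction at most $\eta$ of the elements $s\in S$.
\end{lemma}

\begin{proof}
Put $M=800L$. For $\tau\le\delta/M$ let $S=[-\delta,\delta]\cap M\tau\Z$, so
that $|S|\ge\delta/(M\tau)$. We may assume $f(c)=g(c)=0$. Since $|f|\le12$,
the function $w=-f/(Mg)$ is $1$-Lipschitz on $A_0=\{|g|\ge\frac18\}$.

Suppose $z\in Z_\tau(f+sg)$ and $|g(z)|\ge\frac14$. There is a $\tau$-path in
$\{|f+sg|\le\tau\}$ from $z$ to a point at distance $>\frac12$ from $z$. Stop
it at its first point outside $B(z,\frac1{16L})$. The stopped path lies in
$B(z,\frac1{8L})\subset A_0$, and on it
$$
\Big|w-\frac sM\Big|=\frac{|f+sg|}{M|g|}\le\tau\,.
$$
As $s/M\in\tau\Z$, Lemma \ref{lem-count}, applied to $w:A_0\to\R$, shows that
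there are at most $16LC_1\tau^{1-q}$ such $s$. They form a fraction at most
$16LC_1M\tau^{2-q}/\delta$ of $S$, which is $\le\eta$ for small $\tau$.
\end{proof}

\subsection{Choice of constants}
All the constants chosen here depend only on $C_0$ and $q$. Fix an integer
$N>96^qC_0$. A $(C_0,q)$-homogeneous space of diameter $\le12$ cannot contain
$N$ points with mutual distances $>\frac18$.

Let $\tau_0=\frac1{10}$. For $j=1,\ldots,N$ in turn, use $q<2$ to choose
$\ell_j\in(0,\tau_{j-1}]$ with
\begin{equation}
\label{eqn-ell}
C_1\ell_j^{1-q}<\lfloor\tau_{j-1}/\ell_j\rfloor\,,
\end{equation}
put
$$
L_j=100/\ell_j\,,\qquad \delta_j=10^{-5}\ell_j/L_j\,,
$$
and let $\tau_j$ and $S_j$ be given by Lemma \ref{lem-pencil} with $L=L_j$,
$\delta=\delta_j$ and $\eta=\frac1{2N}$. In particular
$\ell_{j+1}\le\tau_j\le10^{-5}\ell_j$, and $\sum_j\delta_jL_j<1$.

Let $\alpha>0$ be the minimum over $j$ of the mean of $|s|$ on $S_j$. Finally,
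fix an integer $m\ge\max(L_N,8/\alpha)$. Then $m\ge1000$, and
$12/m\le\ell_j/6$ for every $j$.

\subsection{Hierarchies of cells}

\begin{definition}
A {\bf cell} is a set $A\subset Y$, together with a center $c_A$ and a radius
$\rho_A\in\{m^i\mid i\in\Z\}$, such that
$$
B(c_A,5\rho_A)\subset A\subset B(c_A,6\rho_A)\,.
$$
A {\bf hierarchy} is a finite family of cells in which distinct cells of equal
radius are disjoint, and a cell is contained in every cell of larger radius
which it meets.
\end{definition}

A hierarchy is a forest. The {\bf parent} of $A'$ is the cell of least radius
$>\rho_{A'}$ which contains $A'$, and $A'$ is a {\bf child} of that cell. A
cell without a parent is a {\bf root}. The next lemma is the usual coloring of
nets, as in \cite{Ass83}.

\begin{lemma}
\label{lem-hierarchies}
There is a $\kappa=\kappa(C_0,q)$ such that for every finite set $\mathcal R$
of even powers of $m$, one can find $\kappa$ hierarchies with the following
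property. For all $y\in Y$ and $\rho\in\mathcal R$, one of them contains a
cell $A'$ of radius $\rho$, with $d(y,c_{A'})\le\rho/m$, which has a parent
with the same center.
\end{lemma}

\begin{proof}
For each $\rho\in\mathcal R$ take a maximal subset of $Y$ with mutual
distances $>\rho/m$. Color it greedily with
$\kappa=\lceil C_0(24m^2)^q\rceil$ colors, so that points of equal color are
more than $12m\rho$ apart. Fix a color. Each point of that color will be the
center of two cells, of radii $\rho$ and $m\rho$.

We define the cells in order of increasing radius, letting $A$ be the union of
$B(c_A,5\rho_A)$ and all cells of smaller radius which meet this ball. By
induction $A\subset B(c_A,(5+\frac{12}m)\rho_A)$, so cells of equal radius are
disjoint. If a smaller cell meets $A$, then it meets the ball, or it meets a
smaller cell which does. Since intersecting smaller cells are nested, it is
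contained in $A$ in either case.
\end{proof}

When we work {\bf in the units of a cell $A$}, we divide all distances and all
function values by $\rho_A$, and write $c=c_A$. Then $\diam A\le12$, and the
sets $Z_\tau(f)$ are formed in $A$ with basepoint $c$.

\section{Construction of the tilts}
\label{sec-tilts}

In this section we fix a hierarchy and an index $j\in\{1,\ldots,N\}$, and we
write $\ell=\ell_j$ and $\tau=\tau_{j-1}$. Thus $\ell\le\tau\le\frac1{10}$. We
first show how to correct a function on a single cell. A tilt is then obtained
from a bump function by iterating the correction.

\subsection{The graph of a function on a cell}
Let $A$ be a cell and let $f:A\to\R$ be $1$-Lipschitz. We work in the units of
$A$, and subtract a constant so that $f(c)=0$. The following graph is the one
used in \cite[Section 4]{CK13}.

A {\bf vertex} is a pair $v=(t_v,U_v)$, where $t_v\in\ell\Z$ and $U_v$ is an
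$\ell$-component of $\{|f-t_v|\le\ell\}$. Vertices $v,w$ span an {\bf edge}
$e$ if $|t_v-t_w|=\ell$ and $U_e=U_v\cap U_w$ is nonempty. We write $I_e$ for
the closed interval between $t_v$ and $t_w$, and $U_e^+$ for the closed
$\ell$-neighborhood of $U_e$ in $A$. For each interval $I$ of the grid
$\ell\Z$, the sets $U_e$ with $I_e=I$ partition $f^{-1}(I)$.

A vertex $v$ is {\bf large} if $\diam U_v>1$. It is {\bf marked} if it is not
large and $U_v\subset B(c,4)$. If $v$ is neither large nor marked, then $U_v$
is disjoint from $B(c,3)$.

\begin{definition}
A child $A'$ of $A$ is {\bf $j$-flat for $f$} if there are a marked vertex $v$
and a point $z\in A'\cap U_v$ with $|f(z)-t_v|\le\ell/2$.
\end{definition}

\begin{lemma}[Persistence of flatness]
\label{lem-flat}
Suppose $j<N$, and let $\tilde f:A\to\R$ be $1$-Lipschitz, with
$\tilde f(c)=0$ and $|\tilde f-f|\le\ell/10$. A child which is $j$-flat for
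$f$ is $(j+1)$-flat for $\tilde f$.
\end{lemma}

\begin{proof}
Take $v$ and $z$ as in the definition. In the graph defined by $\tilde f$ and
$\ell_{j+1}$, choose a vertex $\tilde v$ with $z\in U_{\tilde v}$ and
$|\tilde f(z)-t_{\tilde v}|\le\ell_{j+1}/2$. On $U_{\tilde v}$ we have
$$
|f-t_v|\le\tfrac12\ell+\tfrac2{10}\ell+\tfrac32\ell_{j+1}\le\ell\,.
$$
Hence $U_{\tilde v}\subset U_v$, and so $\tilde v$ is marked.
\end{proof}

\subsection{Correcting a function on one cell}
The next condition is the one which will survive iteration with no loss in the
constants.

\begin{definition}
A function $g$ is {\bf tame} on a set $E\subset A$ if
$$
g(z)=\theta(f(z))+H(f(z),z)\qquad(z\in E)\,,
$$
where $\theta:\R\to\R$ is $\frac6\ell$-Lipschitz and $H:\R\times E\to\R$ is
$1$-Lipschitz in each variable separately.
\end{definition}

Tameness is unaffected by a change of units, or by adding a constant to $f$.

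\begin{proposition}
\label{prop-step}
If $g$ is tame on $A$, there is a function $\hat g:A\to\R$ with the following
properties.
\begin{enumerate}
\item $\hat g$ is $\frac{61}\ell$-Lipschitz, $|\hat g-g|\le10$,
$\hat g(c)\ge g(c)-1$, and $\hat g=g$ outside $B(c,4)$.
\item On each child which is $j$-flat for $f$, we have
$\hat g=\hat\theta\circ f$ for some $\frac{60}\ell$-Lipschitz function
$\hat\theta:\R\to\R$.
\item On every other child, $\hat g$ is tame.
\item If $c$ lies in a child which is not $j$-flat for $f$, there is a point
$z^*\in Z_\tau(f)$ such that
$$
|\hat g-\hat g(c)|\ge\tfrac3{10}
\quad\text{on}\quad Z_{\ell/1000}(f)\cap B(z^*,\tfrac18)\,.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta,H$ be as in the definition. Moving a constant from $H$ to
$\theta$, we arrange that $H(0,c)=0$. Put
\begin{align*}
\Gamma(t,z)&=\theta(t)+H(t,z)\,,\\
\Gamma^+(t,z)&=\theta(t)+\max\big(H(t,z),\,1-d(c,z)\big)\,.
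\end{align*}
The maximum is again $1$-Lipschitz in each variable. Since
$H(t,z)\ge-|t|-d(c,z)$, we have $0\le\Gamma^+-\Gamma\le2$ when $|t|\le\tau$.

\medskip
{\em Step 1. Functions attached to vertices.}
By Lemma \ref{lem-count} and (\ref{eqn-ell}), there are $t_\pm\in\ell\Z$, with
$-\tau\le t_-<0<t_+\le\tau$, such that no vertex $v$ with $t_v=t_\pm$ is
large. Call $v$ {\em central} if it is large and $t_-<t_v<t_+$, and let $P$ be
the union of the sets $U_v$ over all central $v$. Then $P\subset Z_\tau(f)$.

If $|H(0,\cdot)|\le\frac12$ on $P$, we declare all central vertices to be
{\em raised}. Otherwise no vertex is raised. Put $\Gamma_v=\Gamma^+$ if $v$ is
raised, and $\Gamma_v=\Gamma$ if not. For each marked $v$ choose a point
$p_v\in U_v$. Define $1$-Lipschitz functions $G_v:A\to\R$ by
$$
G_v(z)=
\begin{cases}
\Gamma(t_v,p_v)&\text{if $v$ is marked,}\\
\Gamma_v(t_v,z)&\text{otherwise.}
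\end{cases}
$$

Raising has no effect far from $c$. More precisely, if $v$ is raised and
$z_0\in U_v\setminus B(c,3)$, then
\begin{equation}
\label{eqn-inactive}
\Gamma^+(t,z)=\Gamma(t,z)\qquad\text{for } |t|\le\tau,\ d(z,z_0)\le\ell\,,
\end{equation}
because $H(t,z)\ge-\frac12-\tau-\ell$, whereas $1-d(c,z)\le-2+\ell$.

\medskip
{\em Step 2. Functions attached to edges.}
For an edge $e$ with endpoints $v,w$, we define $G_e:I_e\times U_e^+\to\R$ in
such a way that $G_e(t_v,\cdot)=G_v$ and $G_e(t_w,\cdot)=G_w$ on $U_e^+$.

Suppose first that neither endpoint is marked. Then $\Gamma_v=\Gamma_w$ on
$I_e\times U_e^+$. To see this, we may assume that $v$ is raised and $w$ is
not. Then $t_-\le t_w\le t_+$, and $w$ is not central, so it is not large.
Hence $U_w$ misses $B(c,3)$, and (\ref{eqn-inactive}) applies. We let $G_e$ be
this common restriction.

Suppose next that an endpoint is marked, and call it $v$; if both are, choose
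either. Divide $I_e$ into thirds, numbered starting from $t_v$. Let
$G_e(\cdot,z)$ be affine on each third, with the successive values
\begin{equation}
\label{eqn-values}
G_v(p_v)\,,\quad G_w(p_v)\,,\quad G_w(p_v)\,,\quad G_w(z)
\end{equation}
at the four division points. Then $G_e$ is independent of $z$ on the first two
thirds, and on all of $I_e$ if $w$ is marked too. Since $d(z,p_v)\le2$ for
$z\in U_e^+$, it is $\frac6\ell$-Lipschitz in $t$ on the last two thirds. For
$z\in U_e$, each number in (\ref{eqn-values}) differs from
$g(z)=\Gamma(f(z),z)$ by at most
\begin{equation}
\label{eqn-ten}
\big(\tfrac6\ell+1\big)\ell+1+2\le10\,.
\end{equation}
The three terms account for changing the first argument of $\Gamma$, moving
the second within the set of a marked vertex, and raising. In particular the
slope on the first third is at most $\frac{60}\ell$.

In both cases, therefore, $G_e$ is $\frac{60}\ell$-Lipschitz in $t$ and
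$1$-Lipschitz in $z$. We define
$$
\hat g(z)=G_e(f(z),z)\qquad(z\in U_e)\,.
$$
This is unambiguous. If $z$ lies in $U_e$ for two edges $e$, then they share a
vertex $v$ with $t_v=f(z)$, and both give the value $G_v(z)$.

\medskip
{\em Step 3. Proof of (1).}
Let $E\subset A$ be nonempty with $\diam E\le\ell$, and let $J$ be the
smallest interval containing $f(E)$. If $J$ lies in an interval of the grid,
then $E\subset U_e$ for a single edge $e$. Otherwise $J$ has one grid point in
its interior, and $E\subset U_e\cup U_{e'}$, where $e,e'$ share a vertex at
that level and both $U_e$ and $U_{e'}$ meet $E$. We call these one or two
edges the edges of $E$. For each of them $E\subset U_e^+$. So their functions
fit together to a function $G_E:J\times E\to\R$, which is
$\frac{60}\ell$-Lipschitz in $t$ and $1$-Lipschitz in $z$, and
$\hat g(z)=G_E(f(z),z)$ on $E$.

Taking $E$ to be a pair of points gives the Lipschitz bound at distances
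$\le\ell$. We have $|\hat g-g|\le10$ by (\ref{eqn-ten}) and the bound on
$\Gamma^+-\Gamma$. As $g$ is $(\frac6\ell+2)$-Lipschitz, this gives the
Lipschitz bound at distances $\ge\ell$. If $z\in U_e\setminus B(c,4)$, then
$e$ has no marked endpoint, and $\hat g(z)=g(z)$ by (\ref{eqn-inactive}).
Finally, let $v_0$ be the vertex with $t_{v_0}=0$ and $c\in U_{v_0}$. Then
$\hat g(c)=G_{v_0}(c)\ge g(c)-1$.

\medskip
{\em Step 4. Proof of (2) and (3).}
Let $A'$ be a child. It has diameter $\le12/m\le\ell/6$, so we may take $E=A'$
in Step 3. Functions of $t\in J$ will be extended to $\R$ by composing with
the nearest point retraction $\R\to J$.

Suppose $A'$ is $j$-flat, and let $v$ be a marked vertex as in the definition.
Then $A'\subset U_v$, and $|t-t_v|\le\frac23\ell$ on $J$. Each edge of $A'$
therefore has $v$ as an endpoint, and $G_{A'}$ is independent of $z$. This
proves (2).

Suppose $A'$ is not $j$-flat, and let $e$ be one of its edges. We claim that
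$G_e=\theta_e(t)+H_e(t,z)$ on $(J\cap I_e)\times A'$, with the Lipschitz
bounds required for tameness. This is clear if $e$ has no marked endpoint. If
$v$ is a marked endpoint, then $|f-t_v|>\ell/2$ on the nonempty set
$A'\cap U_e$. It follows that the other endpoint $w$ is unmarked, and that $J$
misses the first third of $I_e$. So for $t\in J\cap I_e$,
$$
G_e(t,z)=G_w(p_v)+\chi(t)\big(G_w(z)-G_w(p_v)\big)\,,
$$
where $0\le\chi\le1$ and $\chi$ is $\frac3\ell$-Lipschitz. Put
$$
\theta_e(t)=G_e(t,c_{A'})\,,\qquad
H_e(t,z)=\chi(t)\big(G_w(z)-G_w(c_{A'})\big)\,.
$$
Then $\theta_e$ is $\frac6\ell$-Lipschitz. The function $H_e$ is $1$-Lipschitz
in $z$, and its Lipschitz constant in $t$ is at most
$\frac3\ell\diam A'\le1$. This proves the claim. If there are two edges
$e,e'$, then $H_e-H_{e'}$ is constant on $A'$ at their common level. After
moving this constant from $H_e$ to $\theta_e$, the two decompositions fit
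together, and (3) follows.

\medskip
{\em Step 5. Proof of (4).}
By hypothesis $v_0$ is not marked. Since $c\in U_{v_0}$, it is large, and
hence central. Let $h=G_{v_0}-G_{v_0}(c)$. There is a point $z^*\in P$ with
$|h(z^*)|\ge\frac12$. Indeed, if no vertex is raised, then $h=H(0,\cdot)$, and
this is why none was raised. If the central vertices are raised, pick
$z^*\in U_{v_0}$ with $d(c,z^*)>\frac12$; then
$$
h(z^*)=\max\big(H(0,z^*),\,1-d(c,z^*)\big)-1\le-\tfrac12\,.
$$

Now let $z\in Z_{\ell/1000}(f)\cap B(z^*,\frac18)$. The vertex $v$ with
$t_v=0$ and $z\in U_v$ is large, hence central, so $G_v=G_{v_0}$. Thus
$|\hat g(z)-G_{v_0}(z)|\le\frac{60}\ell|f(z)|\le\frac6{100}$, and
$$
|\hat g(z)-\hat g(c)|\ge|h(z)|-\tfrac6{100}
\ge\tfrac12-\tfrac18-\tfrac6{100}\ge\tfrac3{10}\,.
$$
\end{proof}

\subsection{Iterating the correction}
We return to the original units. Given a cell $A$ and a $1$-Lipschitz function
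$f:A\to\R$, we define a function $g[A,j,f]:A\to\R$, called a {\bf tilt}, and a
family of cells, which are said to be {\bf live} for it.

Start with the tame function $\max(3\rho_A-d(c_A,\cdot),0)$, and declare $A$
to be live. Go through the cells in order of decreasing radius. On reaching a
live cell, replace the current function on that cell by the function given by
Proposition \ref{prop-step}, applied in the units of that cell. Then declare
live those of its children which are not $j$-flat for $f$, with one exception:
a child of $A$ itself is not declared live if it misses $B(c_A,4\rho_A)$. By
Proposition \ref{prop-step}(3), the current function is tame on each live cell
when that cell is reached. The tilt is the function obtained at the end. We
fix all the choices involved, including the functions $\theta$ in the next
lemma, once for each triple $(A,j,f)$.

\begin{lemma}
\label{lem-tilt}
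Let $g=g[A,j,f]$.
\begin{enumerate}
\item $g$ is $L_j$-Lipschitz, $|g|\le23\rho_A$, $g=0$ outside
$B(c_A,\frac92\rho_A)$, and $g\ge\rho_A$ on $B(c_A,\rho_A/m)$.
\item If $A'$ is not live but its parent is, then $g=\theta\circ f$ on $A'$,
for some $L_j$-Lipschitz function $\theta:\R\to\R$.
\item Suppose $A_0$ is a live cell whose center lies in a live child. Then, in
the units of $A_0$, there is a $z^*\in Z_{\tau_{j-1}}(f)$ such that
$|g-g(c)|\ge\frac14$ on $Z_{\ell_j/1000}(f)\cap B(z^*,\frac18)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a live cell $A_0$, let $\hat g_{A_0}$ be the function on $A_0$ just after
its correction. The cells containing a given point have distinct radii, so
\begin{equation}
\label{eqn-tail}
|g-\hat g_{A_0}|\le10\rho_{A_0}(m^{-1}+m^{-2}+\cdots)\le\rho_{A_0}/50\,.
\end{equation}
Together with Proposition \ref{prop-step}(4), this gives (3). For (2), note
that the function on $A'$ is not changed after its parent has been corrected.
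At that stage either Proposition \ref{prop-step}(2) applies, or $A'$ is one of
the exceptional children, on which the function is zero.

To prove (1), let $z,z'\in A$, and let $A_0$ be the live cell of least radius
containing both. If a later correction, on a cell of radius $\rho$, changes
the value at $z$, then $z$ is within $4\rho$ of its center and $z'$ is outside
that cell. Hence $\rho\le d(z,z')$. The later changes at $z$ thus add up to at
most $20\,d(z,z')$, and likewise at $z'$. So the Lipschitz constant is at most
$\frac{61}\ell+40\le L_j$. Every live cell other than $A$ lies in
$B(c_A,(4+\frac{12}m)\rho_A)$, which gives the statement about the support.
The other two bounds follow from (\ref{eqn-tail}), since
$|\hat g_A|\le13\rho_A$, and $\hat g_A\ge(2-\frac{61}{\ell m})\rho_A$ on
$B(c_A,\rho_A/m)$, where $\ell m\ge100$.
\end{proof}

\section{Stacks of tilts}
\label{sec-stacks}

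We continue with a fixed hierarchy. In this section we attach a random list of
at most $N$ tilts to each cell. We show that discarding tilts amounts to a
monotone reparametrization, and that there is often room to add a new one.

Give $\Omega=S_1\times\cdots\times S_N$ the uniform probability measure, and
write its elements as $s=(s_1,\ldots,s_N)$.

\begin{definition}
A {\bf stack} on a cell $A$ assigns to each $s\in\Omega$ a list of tilts
$g_1,\ldots,g_n$, of length $n=n(s)\le N$, such that the following conditions
hold. Here $f_0=0$ and $f_j=f_{j-1}+s_jg_j$.
\begin{enumerate}
\item $g_j=g[A_j,j,f_{j-1}]$, where $A_j$ is a proper descendant of $A_{j-1}$
for $j\ge2$.
\item $A$ is live for each $g_j$.
\item Whether $n\ge j$, and if so the cell $A_j$ and the tilt $g_j$, depend
only on $s_1,\ldots,s_{j-1}$.
\end{enumerate}
\end{definition}

The function $f_j$ is defined on $A_j\supset A$. It is $1$-Lipschitz, because
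$\sum_i\delta_iL_i<1$. In the units of $A$, we have
\begin{equation}
\label{eqn-close}
\big|(f_j-f_j(c))-(f_{j-1}-f_{j-1}(c))\big|\le12\delta_jL_j\le\ell_j/2000
\quad\text{on } A\,.
\end{equation}

\subsection{Passing from a cell to its children}
Suppose we have a stack on $A$, and $A'$ is a child of $A$. If $j<n$ and $A'$
is not live for $g_j$, then it is not live for $g_{j+1}$. Indeed $A_j\ne A$,
so $A'$ must be $j$-flat for $f_{j-1}$; by (\ref{eqn-close}) and Lemma
\ref{lem-flat}, it is then $(j+1)$-flat for $f_j$. Hence the tilts for which
$A'$ is live form an initial segment $g_1,\ldots,g_k$ of the list. We write
$k=k_{A'}(s)$. By condition (3), the event $\{k_{A'}\ge j\}$ depends only on
$s_1,\ldots,s_{j-1}$. Thus $k_{A'}$ is a stopping time: the event
$\{k_{A'}=k\}$ depends only on $s_1,\ldots,s_k$.

We define a stack on $A'$ by keeping $g_1,\ldots,g_k$, discarding the other
tilts, and appending $g[A',k+1,f_k]$ if $k<N$. Conditions (1) and (2) are
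clear. Condition (3) holds because the $j$th entry is an old one when
$k_{A'}\ge j$ and the new one when $k_{A'}=j-1$, and both events depend only
on $s_1,\ldots,s_{j-1}$.

On a root $A$ we take the list with the single entry $g[A,1,0]$, and put
$k_A=0$. By induction, every cell $A$ now has a stack. In terms of that stack,
with $k=k_A(s)$ and $n=n(s)=\min(k+1,N)$, define $1$-Lipschitz functions on
$A$ by
$$
\Psi_A^s=f_k\,,\qquad\Phi_A^s=f_n\,.
$$
Thus $\Psi_A^s$ is determined by $s_1,\ldots,s_k$, and
\begin{equation}
\label{eqn-push}
\Phi_A^s-\Psi_A^s=
\begin{cases}
s_{k+1}\,g[A,k+1,\Psi_A^s]&\text{if } k<N,\\
0&\text{if } k=N.
\end{cases}
\end{equation}

\begin{lemma}[Discarding tilts]
\label{lem-discard}
Let $A'$ be a child of $A$. There are increasing functions
$\psi_{A'}^s:\R\to\R$, for $s\in\Omega$, such that
$$
\Phi_A^s=\psi_{A'}^s\circ\Psi_{A'}^s\quad\text{on } A'\,.
$$
Moreover, if we fix $t\in\R$ and values $s_1,\ldots,s_k$ for which $k_{A'}=k$,
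then the mean of $\psi_{A'}^s(t)$ over $s_{k+1},\ldots,s_N$ is $t$.
\end{lemma}

\begin{proof}
Use the stack on $A$. For $k<j\le n$, Lemma \ref{lem-tilt}(2) gives
$g_j=\theta_j\circ f_{j-1}$ on $A'$, so that
$f_j=(\id+s_j\theta_j)\circ f_{j-1}$ there. Put $\theta_j=0$ for $j>n$, and
$$
\psi_{A'}^s=(\id+s_N\theta_N)\circ\cdots\circ(\id+s_{k+1}\theta_{k+1})\,.
$$
Each factor is increasing, since $\delta_jL_j<1$. The function $\theta_j$
depends only on $s_1,\ldots,s_{j-1}$, and $s_j$ has mean zero. The last
assertion follows by averaging over $s_N,\ldots,s_{k+1}$, in that order.
\end{proof}

\subsection{The height of the stack}

\begin{lemma}[Room for a new tilt]
\label{lem-room}
If $A'$ is a child of $A$ which contains $c_A$, then $k_{A'}<N$ with
probability at least $\frac12$.
\end{lemma}

\begin{proof}
Use the stack on $A$ and the units of $A$. For $0\le j\le n$, put
$Z_j=Z_{\tau_j}(f_j)$. By (\ref{eqn-monotone}) and (\ref{eqn-close}),
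\begin{equation}
\label{eqn-nested}
Z_j\subset Z_{\ell_j/1000}(f_{j-1})\subset Z_{j-1}\qquad(1\le j\le n)\,.
\end{equation}
If we fix values $s_1,\ldots,s_{j-1}$ for which $n\ge j$, then $f_{j-1}$ and
$g_j$ are fixed, and Lemma \ref{lem-pencil} applies to the variable $s_j$.
Summing over $j$, we find that with probability at least $\frac12$,
\begin{equation}
\label{eqn-good}
|g_j-g_j(c)|<\tfrac14\quad\text{on } Z_j\,,\qquad\text{for all } 1\le j\le n\,.
\end{equation}

Suppose that (\ref{eqn-good}) holds and $k_{A'}=N$. Then $n=N$, and $A'$ is
live for every $g_j$. Let $z_j\in Z_{j-1}$ be the point which Lemma
\ref{lem-tilt}(3) provides for $g_j$. By (\ref{eqn-nested}) and
(\ref{eqn-good}), the ball $B(z_j,\frac18)$ is disjoint from $Z_j$. But $Z_j$
contains $z_i$ for all $i>j$. So $z_1,\ldots,z_N$ have mutual distances
$>\frac18$, contrary to the choice of $N$.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}
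\label{sec-proof}

We now pull a hierarchy back to $X$, and run the construction of Section
\ref{sec-stacks} with independent parameters on different components. This
gives a random function on $X$. We estimate it from above and below, and then
combine the functions coming from the hierarchies of Lemma
\ref{lem-hierarchies}.

\subsection{The random function of a hierarchy}
A {\bf piece} is a pair $a=(A,V)$, where $A$ is a cell and $V$ is a
$\rho_A$-component of $u^{-1}(A)$. We write $\rho_a=\rho_A$, and $x\in a$ for
$x\in V$. If $A'$ has parent $A$, then the parent of a piece $b=(A',V')$ is
the unique piece $a=(A,V)$ with $V'\subset V$. The pieces containing a given
point form a chain in the resulting forest, and have distinct radii.

Let $\xi^a$ be independent uniform elements of $\Omega$, one for each piece.
We define a random element $s^a\in\Omega$ and a random increasing function
$\phi^a:\R\to\R$ by induction. For a root, put $s^a=\xi^a$ and $\phi^a=\id$.
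If $b=(A',V')$ is a child of $a$, let $k=k_{A'}(s^a)$, and put
$$
s^b=(s^a_1,\ldots,s^a_k,\xi^b_{k+1},\ldots,\xi^b_N)\,,\qquad
\phi^b=\phi^a\circ\psi_{A'}^{s^a}\,.
$$
Since $k_{A'}$ is a stopping time, $k_{A'}(s^b)=k$ and
$\Psi_{A'}^{s^b}=\Psi_{A'}^{s^a}$.

\begin{lemma}
\label{lem-isometry}
For each piece $a$, the variable $s^a$ is uniform on $\Omega$, and
$\E(\phi^a(t)\mid s^a)=t$ for all $t\in\R$. Consequently, if $T,T'$ are real
functions of $s^a$, then
\begin{equation}
\label{eqn-isometry}
\E|\phi^a(T)-\phi^a(T')|=\E|T-T'|\,.
\end{equation}
\end{lemma}

\begin{proof}
The first sentence is clear for roots. Assume it for $a$, and let $b$ be a
child as above. Exchanging the coordinates of $s$ and $\xi$ with index
$>k_{A'}(s)$ defines an involution of the set of pairs
$(s,\xi)\in\Omega\times\Omega$. Hence $s^b$ is uniform. It also follows that,
conditionally on $s^b$, the first $k$ coordinates of $s^a$ are those of $s^b$
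and the others are uniform. Since $\xi^b$ is independent of $(\phi^a,s^a)$,
the inductive hypothesis gives
$$
\E(\phi^b(t)\mid s^a,\xi^b)=\psi_{A'}^{s^a}(t)\,.
$$
By Lemma \ref{lem-discard}, the conditional expectation of this given $s^b$ is
$t$.

For (\ref{eqn-isometry}), condition on $s^a$. As $\phi^a$ is increasing,
$\phi^a(T)-\phi^a(T')$ then has a fixed sign, and its mean is $T-T'$.
\end{proof}

For a piece $a=(A,V)$ and $x\in V$, put
$$
F^a(x)=\phi^a\big(\Phi_A^{s^a}(u(x))\big)\,,\qquad
\Delta^a(x)=F^a(x)-\phi^a\big(\Psi_A^{s^a}(u(x))\big)\,,
$$
and let $\Delta^a=0$ outside $V$. Our random function is
$$
F=\sum_a\Delta^a\,.
$$
For a root, $\Delta^a=F^a$ on $a$. If $b$ is a child of $a$, then
$\Delta^b=F^b-F^a$ on $b$, by Lemma \ref{lem-discard}. So on any piece $a$,
the terms of $F$ indexed by $a$ and its ancestors add up to $F^a$.

\subsection{Estimates}
By (\ref{eqn-isometry}), (\ref{eqn-push}) and Lemma \ref{lem-tilt}(1), for
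$x\in a=(A,V)$ we have
\begin{equation}
\label{eqn-increment}
\E|\Delta^a(x)|=\E\big|\Phi_A^{s^a}(u(x))-\Psi_A^{s^a}(u(x))\big|\le\rho_a\,.
\end{equation}

\begin{lemma}
\label{lem-upper}
$\E|F(x)-F(y)|\le9\,d(x,y)$ for all $x,y\in X$.
\end{lemma}

\begin{proof}
If some piece contains both points, let $a$ be the one of least radius. The
pieces containing both points contribute $F^a(x)-F^a(y)$. Since
$\Phi_A^s\circ u$ is $1$-Lipschitz, (\ref{eqn-isometry}) gives
$\E|F^a(x)-F^a(y)|\le d(x,y)$.

Now let $b=(A',V')$ contain $x$ but not $y$, and suppose that $\Delta^b(x)$ is
not identically zero. Then $u(x)\in B(c_{A'},\frac92\rho_b)$. If we had
$d(x,y)\le\rho_b/2$, then $u(y)$ would lie in $A'$, and so $y$ would lie in
$V'$. Hence $\rho_b<2\,d(x,y)$. By (\ref{eqn-increment}), these pieces
contribute at most $4\,d(x,y)$ in total. The same holds with $x$ and $y$
exchanged.
\end{proof}

\begin{lemma}
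\label{lem-lower}
Let $b=(A',V')$ be a piece, and suppose that $A'$ has a parent with the same
center. If $x\in b$, $y\notin b$ and $d(u(x),c_{A'})\le\rho_b/m$, then
$$
\E|F(x)-F(y)|\ge\alpha\rho_b/4\,.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem-room}, $k=k_{A'}(s^b)$ is less than $N$ with probability at
least $\frac12$. In that case the tilt in (\ref{eqn-push}) is at least
$\rho_b$ at $u(x)$. Given the value of $k$, the coordinate $s^b_{k+1}$ is
uniform on $S_{k+1}$. So the equality in (\ref{eqn-increment}) yields
$\E|\Delta^b(x)|\ge\alpha\rho_b/2$.

Let $\tilde F$ and $\tilde\Delta^a$ be obtained by replacing $\xi^b$ with
$-\xi^b$. This does not change their distribution, and it affects only the
terms indexed by $b$ and its descendants. In particular $\tilde F(y)=F(y)$.
The replacement leaves $\phi^b$, $k$ and $\Psi_{A'}^{s^b}$ unchanged, and
reverses the sign of (\ref{eqn-push}). Since $\phi^b$ is increasing, we get
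$\Delta^b(x)\tilde\Delta^b(x)\le0$, and therefore
$\E|\Delta^b(x)-\tilde\Delta^b(x)|=2\,\E|\Delta^b(x)|$. The radii of the
proper descendants of $b$ which contain $x$ add up to at most $2\rho_b/m$.
Using (\ref{eqn-increment}) for these, we obtain
$$
2\,\E|F(x)-F(y)|\ge\E|F(x)-\tilde F(x)|
\ge\alpha\rho_b-\frac{4\rho_b}m\ge\frac{\alpha\rho_b}2\,.
$$
\end{proof}

\subsection{The embedding of a finite space}
For distinct $x,y\in X$, let $\rho(x,y)$ be the even power $\rho$ of $m$ with
$$
12C\rho<d(x,y)\le12Cm^2\rho\,.
$$
Apply Lemma \ref{lem-hierarchies} to the set of all these numbers, and let
$F_1,\ldots,F_\kappa$ be the random functions of the resulting hierarchies.
Together they define a map $\mathbf F$ from $X$ to $L_1$ of the disjoint union
of the $\kappa$ probability spaces, with
$$
\|\mathbf F(x)-\mathbf F(y)\|_{L_1}=\sum_i\E|F_i(x)-F_i(y)|\le9\kappa\,d(x,y)
$$
by Lemma \ref{lem-upper}.

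Given $x\ne y$, take the cell $A'$ which Lemma \ref{lem-hierarchies} provides
for the point $u(x)$ and the radius $\rho=\rho(x,y)$. Since
$\diam A'\le12\rho$ and $u$ is $C$-light, the piece over $A'$ which contains
$x$ has diameter $\le12C\rho$. So it does not contain $y$, and Lemma
\ref{lem-lower} gives
$$
\|\mathbf F(x)-\mathbf F(y)\|_{L_1}\ge\frac{\alpha}{48Cm^2}\,d(x,y)\,.
$$
This proves Theorem \ref{thm-main} under Assumption \ref{ass-finite}, with
$D=432\,\kappa m^2/\alpha$.

\subsection{Removing Assumption \ref{ass-finite}}
\label{subsec-general}
Let $X$ and $Y$ be arbitrary, and fix $x_0\in X$. For each finite set
$K\subset X$ containing $x_0$, the restriction $u:K\to u(K)$ is $C$-light. So
there is a noncontracting $DC$-Lipschitz map from $K$ to an $L_1$ space which
sends $x_0$ to $0$. Choose an ultrafilter on the family of these sets which
contains $\{K\mid x\in K\}$ for every $x\in X$. The maps induce a
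noncontracting $DC$-Lipschitz map from $X$ to the ultraproduct of the $L_1$
spaces, which is again an $L_1$ space \cite{DCK72}. This proves Theorem
\ref{thm-main}, and with it Theorem \ref{thm-special}.\qed

\section{The examples in Theorems \ref{thm-sharp} and \ref{thm-infinite}}
\label{sec-examples}

Both spaces are unions of graphs of Lipschitz maps over a cube in $\R^n$,
which branch at a very sparse sequence of scales. We take $n=1$ for Theorem
\ref{thm-infinite} and $n=2$ for Theorem \ref{thm-sharp}. The use of
differentiation to restrict maps to $L_1$ follows \cite{CK10b,LR10,LS11}.

\subsection{The construction}
We give $\R^n$ the Euclidean metric, and products the maximum metric. For each
$k\ge1$ we define a finite family $\G_k$ of $1$-Lipschitz functions
$\R^n\to[0,1]$ which vanish outside the open unit ball. Write
$t_+=\max(t,0)$.
\begin{itemize}
\item If $n=2$, then $\G_k$ consists of the two functions $0$ and $(1-|z|)_+$.
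\item If $n=1$, then $\G_k$ consists of the $2^k$ functions
$$
z\mapsto\sum_{i=1}^k\sigma_i\min\big(2^{-i},(2^{1-i}-|z|)_+\big)\,,
\qquad\sigma\in\{0,1\}^k\,.
$$
The $i$th term varies only where $2^{-i}\le|z|\le2^{1-i}$.
\end{itemize}
Let $T_k\subset\R^n\times\R$ be the union of the graphs of these functions
over the closed unit ball. For $r\le R$, a subset of $T_k$ of diameter $\le R$
can be covered by
\begin{equation}
\label{eqn-cover}
\const\cdot(R/r)^n\log(2R/r)
\end{equation}
sets of diameter $\le r$, with an absolute constant. For $n=2$ this is clear.
For $n=1$, the part of $T_k$ over $2^{-i}\le|z|\le2^{1-i}$, for any $i\ge1$,
consists of segments of length $2^{-i}$, at most four of which start at each
height in $2^{1-i}\Z$. So the portion of the subset in this part, or in the
part over $|z|\le r$, needs at most $\const\cdot R/r$ sets. The subset is
contained in at most $\const\cdot\log(2R/r)$ such parts.

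We will choose numbers $r_k>0$, and finite sets $P_k\subset[0,1]^n$ with
mutual distances $>3r_k$. For $\omega\in\prod_k\G_k$ put
$$
b_k^\omega(z)=\sum_{p\in P_k}r_k\,\omega_k\Big(\frac{z-p}{r_k}\Big)\,,\qquad
\iota_\omega(z)=\big(z,b_1^\omega(z),b_2^\omega(z),\ldots\big)\,.
$$
Each $b_k^\omega$ is $1$-Lipschitz, so
$\iota_\omega:\R^n\to\R^n\times\ell_\infty$ is an isometric embedding. Our
space is
$$
X=\bigcup_\omega\iota_\omega\big([-1,2]^n\big)\,.
$$

Put $r_0=1$, and suppose that the choices have been made for indices less than
$k$. There are at most $M_k=\prod_{i<k}|\G_i|$ maps of the form
$z\mapsto(z,b_1^\omega(z),\ldots,b_{k-1}^\omega(z))$; we call them
$k$-sheets. At each point outside a closed null set, any two $k$-sheets either
differ, or agree on a neighborhood. By compactness, there are a compact set
$E_k\subset[0,1]^n$ of measure $\ge\frac12$ and an $\epsilon_k>0$ such that,
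for $p\in E_k$, any two $k$-sheets either agree on $B(p,\epsilon_k)$, or map
this ball to sets more than $\epsilon_k$ apart. Let
$$
r_k=\tfrac12\min\big(r_{k-1},\,\epsilon_ke^{-M_k}\big)\,,
$$
and let $P_k$ be a maximal subset of $E_k$ with mutual distances $>3r_k$. The
balls $B(p,r_k)$, for $p\in P_k$, are disjoint, and their total measure is at
least $3^{-n}/2$.

\begin{lemma}
$X$ is compact and has Assouad dimension $n$.
\end{lemma}

\begin{proof}
Since $r_k\to0$, the space $X$ is a continuous image of
$[-1,2]^n\times\prod_k\G_k$. It contains a cube, so its dimension is at least
$n$.

Let $W\subset X$ have diameter $\le R$, and let $r\le R$. Let $k$ be the
largest index such that $r_k\ge r$ and the coordinate $b_k$ does not vanish
identically on $W$. The later coordinates take values in $[0,r]$ on $W$, and
can be ignored. If there is no such $k$, then $\const\cdot(R/r)^n$ sets of
diameter $\le r$ cover $W$. Otherwise the projection of $W$ to $\R^n$ meets
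$B(p,r_k)$ for some $p\in P_k$. If $R\le\epsilon_k/2$, this projection lies in
$B(p,\epsilon_k)$, and so $W$ lies over a single $k$-sheet. If
$R>\epsilon_k/2$, then $R/r\ge e^{M_k}$, so the number of $k$-sheets is at
most $\log(R/r)$.

Over one $k$-sheet the first $k-1$ coordinates $b_i$ are $1$-Lipschitz
functions of $z$, so it is enough to cover the corresponding set of pairs
$(z,b_k)$. This set lies in the union of $\R^n\times\{0\}$ and at most
$\const\cdot\max(1,R/r_k)^n$ copies of $T_k$, scaled by $r_k$. Applying
(\ref{eqn-cover}) in each copy, with $\min(R,2r_k)$ in place of $R$, we see
that it satisfies a bound of the form (\ref{eqn-cover}) too. Altogether,
$\const\cdot(R/r)^n\log^2(2R/r)$ sets of diameter $\le r$ cover $W$.
\end{proof}

\subsection{Differentiation}
Let $F$ be a Lipschitz map from $X$ to a Euclidean space if $n=1$, or to $L_1$
if $n=2$. Define the {\bf defect} of a triple $(x,w,y)$ in the target to be
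$|x+y-2w|$ in the first case, and $\|x-w\|+\|w-y\|-\|x-y\|$ in the second. For
a map defined on a ball of $\R^n$, the defect is the supremum of the defects
of the images of the triples $(z,\frac{z+z'}2,z')$ in that ball.

\begin{lemma}
\label{lem-diff}
There are maps $h_k:T_k\to X$, multiplying all distances by $r_k$, such that
$F_k=r_k^{-1}F\circ h_k$ has the following property. The mean, over
$\gamma\in\G_k$, of the defect of $z\mapsto F_k(z,\gamma(z))$ on the unit ball
tends to $0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Let $\beta_k(p,\omega)$ be $r_k^{-1}$ times the defect of
$F_\omega=F\circ\iota_\omega$ on $B(p,r_k)$. These numbers are uniformly
bounded. For each $\omega$ and almost every $z$, they tend to zero uniformly
over $p\in[0,1]^n\cap B(z,r_k)$. When $n=1$, this is because $F_\omega$ is
differentiable almost everywhere. When $n=2$, it follows from Kirchheim's
theorem \cite{Kir94}: for almost every $z$ there is a seminorm $|\cdot|_z$
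with
$$
\|F_\omega(x)-F_\omega(y)\|=|x-y|_z+o(|x-z|+|y-z|)\,.
$$
Give $\prod_k\G_k$ the product of the uniform measures. Apply dominated
convergence to the function of $(z,\omega)$ which equals $\beta_k(p,\omega)$
when $z\in B(p,r_k)$ with $p\in P_k$, and is zero elsewhere. Since the total
measure of these balls is bounded below, the mean of $\beta_k$ over
$P_k\times\prod_i\G_i$ tends to $0$.

For each $k$, fix $p\in P_k$ and $(\omega_i)_{i\ne k}$ for which the mean over
$\omega_k$ does not exceed the overall mean, and put
$h_k(z,\omega_k(z))=\iota_\omega(p+r_kz)$. The coordinates $b_i^\omega$ with
$i\ne k$ are now fixed $1$-Lipschitz functions, so $h_k$ is well defined and
multiplies distances by $r_k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-infinite}}
Let $n=1$, and let $F$ be a Lipschitz map from $X$ to a Euclidean space. All
the graphs in $T_k$ have the endpoints $(\pm1,0)$, and their midpoints are the
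points $(0,i2^{-k})$, $0\le i<2^k$. By Lemma \ref{lem-diff}, the mean over $i$
of the distance from $F_k(0,i2^{-k})$ to $\frac12(F_k(-1,0)+F_k(1,0))$ tends
to $0$. The midpoints are equally spaced and the maps $F_k$ are uniformly
Lipschitz, so the maximum over $i$ tends to $0$ as well. Thus $X$ contains a
$2^{-k}r_k$-path of diameter $\ge r_k/2$ whose image under $F$ has diameter
$o(r_k)$. Hence $F$ is not Lipschitz light.\qed

\subsection{Proof of Theorem \ref{thm-sharp}}
Let $n=2$, and suppose that $F:X\to L_1$ is noncontracting and $L$-Lipschitz.
The space $T=T_k$ consists of two isometric copies of the unit disk with a
common boundary, and their centers $o,o'$ are at distance $1$.

Fix an odd integer $\nu>30L$, and for $i\in\Z/\nu\Z$ let $a_i$ be the boundary
point with argument $i\pi(1+\frac1\nu)$. Let $p_i$ and $p_i'$ be the midpoints
of the chord from $a_i$ to $a_{i+1}$ in the two disks. The points $p_i$ lie on
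the circle of radius $\sin\frac\pi{2\nu}\le\frac2\nu$ about $o$. So there is a
polygonal path of length $\le15/\nu$ whose vertices are $o$ and the $p_i$. The
same holds in the other disk. Let $\mathcal E$ be the set of edges of these
two paths.

For $f:T\to L_1$ write $d_f(x,y)=\|f(x)-f(y)\|$. We claim that
\begin{multline}
\label{eqn-odd}
d_f(o,o')\le\sum_{xy\in\mathcal E}d_f(x,y)\\
+\sum_i\sum_{p\in\{p_i,p_i'\}}
\big(d_f(a_i,p)+d_f(p,a_{i+1})-d_f(a_i,a_{i+1})\big)\,.
\end{multline}
On a finite set, $d_f$ is a nonnegative combination of cut metrics, so it is
enough to treat $f:T\to\{0,1\}$. All terms are nonnegative, and we may assume
that $f(o)\ne f(o')$ and that the first sum vanishes. Then $f(p_i)\ne f(p_i')$
for all $i$. Since $\nu$ is odd, $f(a_i)=f(a_{i+1})$ for some $i$, and one of
the two terms with that index equals $2$. This proves (\ref{eqn-odd}).

Now take $f=F_k$ and let $k\to\infty$. The double sum tends to $0$ by Lemma
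\ref{lem-diff}. We obtain $1\le30L/\nu$, a contradiction.\qed

\end{document}
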